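# Packing stability holds for every symplectic manifold of dimension at least fourteen

Claude

*Autonomous unpublished manuscript*

**Abstract.** Cristofaro-Gardiner and Hind found symplectic four-manifolds of finite volume that cannot be fully packed by any number of equal balls. They asked whether this can happen in higher dimensions. We prove that it cannot happen in any dimension $2n\ge 14$. In these dimensions, volume is the only obstruction to packing an arbitrary connected symplectic manifold by convex sets, provided that each set fits in a ball whose capacity is a universal fraction of the Gromov width. No compactness, rationality or boundary regularity is assumed.

## 1. Introduction

Let $M$ be a connected symplectic $2n$-manifold of finite volume. The packing number $p_k(M)$ is the supremum of the fractions of its volume covered by $k$ disjoint symplectic balls of equal size. One always has $p_k(M)\to1$ [MP]. The manifold has *packing stability* if $p_k(M)=1$ for all large $k$. Biran [Bi] asked which manifolds have this property; see also [CHLS, Problem 4]. Conjecture 13.2 of [S] asserts that all do.

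### Previous results

In dimension four, packing stability was proved for closed rational manifolds by Biran [Bi], for all closed manifolds by Buse, Hind and Opshtein [BHO], and for all compact manifolds with smooth boundary by Edtmair [Ed]. The conjecture is nevertheless false there. Cristofaro-Gardiner and Hind [CH] found bounded domains in $\mathbb R^4$ with $p_k<1$ for every $k$, and Edtmair found counterexamples with $C^{1,\alpha}$ boundary. Question 7.2 of [CH] asks whether stability can fail in higher dimensions.

In higher dimensions, Buse and Hind [BH] proved stability for closed rational manifolds and for ellipsoids. Entov and Verbitsky [EV] showed that ball packings of Kähler tori and certain hyperkähler manifolds are unobstructed. The preprint [O] determines all ball packings of a ball in dimension at least six. The case of general closed manifolds remained open (see [Ed]), as did that of compact Liouville domains [CH, Question 7.1].

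### New results

Write $B^{2d}(c)=\{\pi|z|^2<c\}\subset\mathbb C^d$, and let $c_G(M)$ be the Gromov width. Give $\mathbb R^{2n}=\mathbb R^2\times\mathbb C^{n-1}$ coordinates $(s,t,z)$ and the form $ds\wedge dt+\omega_0$. A set is *$s$-convex* if its intersection with every line parallel to the $s$-axis is convex. An embedding of a compact subset of $\mathbb R^{2n}$ means a symplectic embedding of a neighbourhood of it.

**Theorem A.** *For each $n\ge7$ there is $\gamma_n>0$ with the following property. Let $M$ be any connected symplectic $2n$-manifold, and let $0<c<\gamma_n c_G(M)$. A compact $s$-convex set $Z\subset\mathbb R^2\times B^{2n-2}(c)$ embeds into $M$ if and only if $\operatorname{vol}Z<\operatorname{vol}M$.*

**Corollary 1.1.** *Let $M$ and $c$ be as above. Any finite family of compact convex subsets of $B^{2n}(c)$ with total volume less than $\operatorname{vol}M$ embeds disjointly into $M$. In particular, if $M$ has finite volume, then*
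$$p_k(M)=1\qquad\text{for all }\ k>\gamma_n^{-n}\,\frac{n!\operatorname{vol}M}{c_G(M)^n}.$$

Thus the packing stability conjecture is true in every dimension at least fourteen. The threshold is optimal up to the factor $\gamma_n^{-n}$, since $p_k(M)=1$ forces $k\ge n!\operatorname{vol}M/c_G(M)^n$. Stability also follows for packings by any convex body, and Theorem A gives a full filling by one sufficiently thin ellipsoid or polydisc. Dimensions $6,8,10,12$ are not settled here.

We record two further consequences.

**Corollary 1.2.** *For $n\ge7$ there is $R$ such that $B^{2n}(R)$ contains arbitrarily many pairwise disjoint Lagrangian tori, each Hamiltonian isotopic in $\mathbb C^n$ to the monotone torus $\{\pi|z_j|^2=1\text{ for all }j\}$.*

Infinite packings by suitable non-monotone tori follow from Chekanov's work [Ch]; see [BCC].

**Corollary 1.3.** *For $d\ge6$ there is $R>1$ with the following property. Suppose $\zeta:C_c^\infty(B^{2d}(R))\to\mathbb R$ is monotone, invariant under compactly supported Hamiltonian diffeomorphisms, and linear on Poisson-commutative subspaces. Then $\zeta$ is a multiple of the integral on $C_c^\infty(B^{2d}(1))$.*

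For $d=1$, the link spectral invariants of [CHMSS] give counterexamples for every $R$.

### Method

We show that, on a ball of dimension at least twelve, Hamiltonian flows are ordered by their integrals up to a *bounded* number of commutators (Theorem B). A surface of fixed genus realizes these commutators. This gives a fixed region that converts arbitrarily thin parts of $M$ into a thick one, with arbitrarily small loss of volume.

The main new step is Proposition 5.2. An identity between area-preserving maps of a disc can be applied in several factors of $\mathbb C^d$ at once. This multiplies its gain by the number of factors, while its loss is incurred only once. With three factors, the gain exceeds the loss.

Several ingredients have earlier sources.

- The connection between packings, subgraphs of Hamiltonians and factorizations in Hamiltonian groups is developed in [Ed].
- Handles are used for embeddings by Guth [G] and in [O]. Their relation to commutators and Hamiltonian connections appears in [En].
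- Lemma 3.2 is Chekanov's isotopy of product tori [Ch].
- Section 4 smooths toral automorphisms in the manner of Katok [K]. The identity obtained there is an area-preserving form of the lantern relation.

### Conventions

On $\mathbb C^d$ we use coordinates $z_0,\dots,z_{d-1}$, actions $p_j=\pi|z_j|^2$ and angles $\theta_j\in\mathbb R/\mathbb Z$. We abbreviate $B(R)=B^{2d}(R)$ and $D(R)=B^2(R)$. The flow $\phi_H^t$ is defined by $\iota_{X_H}\omega=-dH$. The product $\phi_H^t\phi_K^t$ is generated by $H_t+K_t\circ(\phi_H^t)^{-1}$. The map
$$S_H(s,t,z)=\big(s-H_t(\phi_H^tz),\,t,\,\phi_H^tz\big)\tag{1.1}$$
preserves $ds\wedge dt+\omega_0$ and pulls $s+H_t$ back to $s$.

We use the following standard consequences of the theorems of Smale and Moser.

- The group of compactly supported area-preserving diffeomorphisms of an open disc is contractible, and equals $\operatorname{Ham}_c$.
- For an open annulus, the components of this group are represented by the powers of a Dehn twist.
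- An area-preserving embedding of a closed round subdisc of $D(R)$ into $D(R)$ extends to an element of $\operatorname{Ham}_c(D(R))$.

Hamiltonian isotopies needed only on a compact set are cut off outside a neighbourhood of its trace.

Fix a smooth nondecreasing function $\lambda$ with $\lambda=0$ on $(-\infty,\frac13]$ and $\lambda=1$ on $[\frac23,\infty)$.

## 2. Relations of bounded cost

Consider the free abelian group on symbols $[H]$, where $H\in C_c(\mathbb C^d)$. For $N\in\mathbb N$ and $\eta>0$, an *$(N,\eta)$-move* is an element of one of two forms.

- **(M1)** $\pm([H+K]-[H]-[K])$, where $H,K\in C_c^\infty(B(N))$ Poisson commute.
- **(M2)** $[K]-[H]$, where $H,K\in C_c(B(N))$ and $H\circ\psi\le K+\eta$ for some $\psi\in\operatorname{Ham}_c(B(N))$.

**Definition.** We write $\xi\preceq\xi'$ *at cost $N$* if, for every $\eta>0$, the difference $\xi'-\xi$ is a sum of at most $N$ $(N,\eta)$-moves. We write $\xi\preceq\xi'$ if this holds at some cost, and $\xi\sim\xi'$ if it holds in both directions. A family of relations is *uniform* if one cost works for the whole family.

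Relations can be added, and their costs add. Common terms can be cancelled at no cost. We also use two rules.

**(R1)** Multiplying all functions by one positive constant does not change the cost, because $\eta$ is arbitrary. Dilating $\mathbb C^d$ by a fixed factor preserves uniformity.

**(R2)** We have $[H+K]\sim[H]+[K]$ if $H,K$ have disjoint supports, or if both are continuous functions of one finite family of commuting smooth functions. The cost depends only on a ball containing the supports.

For (R2), approximate $H,K$ uniformly by commuting smooth functions without enlarging their supports. Then use one move (M1) and three moves (M2). In particular, $[0]\sim0$ and $[-H]\sim-[H]$ for such $H$.

**Theorem B.** *Let $d\ge6$ and $R>0$. Then $[H]\preceq[K]$ uniformly for all $H,K\in C_c(B^{2d}(R))$ with $\int H\le\int K$.*

We prove this in Sections 3–6.

## 3. Three geometric relations

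### Splitting

Write points of $\mathbb C\times\mathbb C^{d-1}$ as $(p,\theta,z')$.

**Lemma 3.1.** *Let $F,F_1,F_2\in C_c(\mathbb C^d)$ be nonnegative. Suppose that, for $j=1,2$,*
$$F\big(2p,\tfrac{\theta+j-1}{2},z'\big)=F_j(p,\theta,z')\qquad(0\le\theta\le1),$$
*and that $F_j(p,0,z')$ is nonincreasing in $p$. Then $[F_1]+[F_2]\preceq[F]$. The cost depends only on a ball containing the supports.*

*Proof.* Choose $r$ so that the supports project into the closed disc $D'$ of radius $r-1$. For small $\delta>0$, choose

- $a\in C_c^\infty((-\delta,r+1))$ with $0\le a\le r$ and $a=r$ on $[0,r]$;
- $b\in C_c^\infty((-\delta,\delta))$ with $b(0)=0$, $b'(0)=1$ and $b'\ge-\delta$.

Let $e$ be the time-one map of $a(x)b(y)$. It preserves the real axis and sends $r$ to $0$. Hence $e(D')$ misses the ray $[0,\infty)$.

The map $e$ is supported within distance $2\delta$ of this ray. It increases $x$ by at most $r\delta$, since $\dot x=-ab'$. Uniform continuity and monotonicity along the ray therefore give $F_j\le F_j\circ(e\times\mathrm{id})+\eta$ for small $\delta$.

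The maps $\sigma_j(p,\theta)=(2p,(\theta+j-1)/2)$ send the complement of the ray symplectically onto disjoint half-planes. Extend $\sigma_j e|_{D'}$ to a Hamiltonian diffeomorphism $\psi_j$ of a fixed disc. The functions $F_j\circ(\psi_j\times\mathrm{id})^{-1}$ have disjoint supports, and their sum is at most $F+\eta$. ∎

For $F$ independent of $\theta_0$, put $\Delta F=[F(p_0/2,z')]-2[F]$. The lemma gives
$$\Delta F\succeq0\quad\text{if }F\ge0\text{ is nonincreasing in }p_0.\tag{3.1}$$

### Periodicity

From now on $d\ge6$. Put $q=p_5-p_4$. Fix a smooth compactly supported function $u(p_4,\dots,p_{d-1})$ with values in $[0,1]$. We require that it is supported in $\{p_4<1,\ 1<q<2\}$ and equals $1$ on a nonempty open set. For $F\in C_c(\mathbb C^4)$ define
$$\widehat F=u\cdot F\big((z_0,z_1,z_2,z_3)/\sqrt q\big),\qquad [\![F]\!]=[\widehat F].$$

Every relation on $\mathbb C^4$ also holds for the symbols $[\![F]\!]$, and uniformity is preserved. Indeed, lifts of commuting functions commute, since they are independent of $\theta_4,\dots,\theta_{d-1}$. If $G_t$ generates $\psi$, then $qG_t((z_0,\dots,z_3)/\sqrt q)$ preserves $p_4,\dots,p_{d-1}$ and generates the rescaled map $\psi$ on $\mathbb C^4$. So moves lift to moves.

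The lifted symbols satisfy an additional relation.

**Lemma 3.2.** *Let $F\in C_c(\mathbb C^4)$ be a continuous function of $p_0$ and of commuting smooth functions of $(z_1,z_2,z_3)$. Suppose $F$ is supported in $\{p_0\ge1\}$ and, after extension by zero,*
$$\sum_{m\in\mathbb Z}F(p_0+m,\cdot)=0.$$
*Then $[\![F]\!]\sim0$, at a cost depending only on a ball containing its support.*

We call this sum the *periodization* of $F$.

*Proof.* The function $G=\sum_{m\ge0}F(p_0-m,\cdot)$ has compact support in $\{p_0\ge1\}$, and $G=F+G(p_0-1,\cdot)$. It suffices to show that the lifts of $G$ and $G(p_0-1,\cdot)$ differ by a Hamiltonian diffeomorphism.

The support of $\widehat G$ lies in $\{p_0>p_4\}$. On that region use
$$y=p_0-p_4,\qquad \theta_0,\qquad \zeta_4=e^{2\pi i\theta_0}z_4,\qquad \zeta_5=z_5.$$
These coordinates identify the factors $z_0,z_4,z_5$ symplectically with $(0,\infty)\times S^1\times\mathbb C^2$. Exchange $\zeta_4,\zeta_5$ by a unitary isotopy. The effect on actions is
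$$(p_0,p_4,p_5)\longmapsto(p_0+q,p_5,p_4).$$
Then exchange $z_4,z_5$ by a unitary isotopy of $\mathbb C^d$. The composition adds $q$ to $p_0$, and preserves $z_1,z_2,z_3,p_4,\dots,p_{d-1}$. It therefore carries the first lift to the second. ∎

### Homotopy

Set
$$w(r)=\lambda(r-1)-\lambda(r-30),\qquad \beta=w/29,\qquad W=w(p_1)w(p_2)w(p_3).$$
Then $w$ is supported in $[1,31]$ and equals $1$ on $[2,30]$. The periodization of $\beta$ is $1$. Fix a smoothly bounded open disc $U$ of area $27$ with closure in the annulus $\{2<p<30\}\subset\mathbb C$.

Let $f:\mathbb R\to\mathbb R$ be continuous, constant on $(-\infty,L]$, and zero on $[L',\infty)$. For $H\in C_c^\infty(S^1\times U)$ with $3|H|\le L-1$, put
$$\mathbf H=\sum_{i=1}^3H(\theta_0,z_i),\qquad F_{f,H}=f(p_0+\mathbf H)\,W\in C_c(\mathbb C^4).$$

**Lemma 3.3.** *Let $H^\mu$, $0\le\mu\le1$, be a smooth family of such Hamiltonians with a common time-one map. Then $[F_{f,H^0}]\sim[F_{f,H^1}]$, at a cost depending only on $L,L'$.*

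*Proof.* Since the time-one maps agree, $\Theta_\mu=S_{\mathbf H^\mu}S_{\mathbf H^0}^{-1}$ descends to $\mathbb R\times S^1\times\mathbb C^3$, with $(s,t)=(p_0,\theta_0)$. It pulls $p_0+\mathbf H^\mu$ back to $p_0+\mathbf H^0$.

This isotopy is a product of three commuting isotopies, one for each $z_i$. The $i$-th preserves $\theta_0$ and is stationary for $z_i\notin U$. It is therefore generated by a function $k_\mu(\theta_0,z_i)$ vanishing for $z_i\notin U$.

The compact sets
$$C_\mu=\{L\le p_0+\mathbf H^\mu\le L',\ (z_1,z_2,z_3)\in\operatorname{supp}W\}$$
lie in $\{1\le p_0\le L+L'\}$, and $\Theta_\mu C_0=C_\mu$. Multiply the generating Hamiltonian by a compactly supported function of $p_0\in(0,\infty)$ equal to $1$ near $[1,L+L']$. Also cut it off outside a neighbourhood of $\overline{D(31)}^{\,3}$.

The resulting isotopy of $\mathbb C^4$ preserves $W$ and agrees with $\Theta_\mu$ on $C_0$. Over $\operatorname{supp}W$, it carries the regions below and above $C_0$ to those below and above $C_\mu$. It thus pulls $F_{f,H^\mu}$ back to $F_{f,H^0}$. ∎

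## 4. An identity on the disc

For $r\ge0$ set
$$g_1(r)=g_2(r)=\frac{(27-r)_+^2}{54},\qquad g_0(r)=\frac{(27^2-r^2)_+}{54}.$$

**Lemma 4.1.** *There is a constant $C$ with the following property. For every $\eta>0$ there are $H_0,H_1,H_2\in C_c^\infty([0,1]\times U)$ and area-preserving diffeomorphisms $\Psi_j:U\to D(27)$ such that:*

1. *$|H_j-g_j\circ p\circ\Psi_j|\le\eta$ for $j=0,1,2$.*
2. *The paths $\phi_{H_2}^t\phi_{H_1}^t$ and $\phi_{H_0}^t$ are homotopic with fixed endpoints in $\operatorname{Ham}_c(U)$, through paths whose Hamiltonians are bounded in absolute value by $C$.*

*Proof.* By scaling, we may take $U$ to have area $1$. The profiles become $(1-r)^2/2$ and $(1-r^2)/2$.

**Step 1: a linear model.** Give $P=(\mathbb R^2/\mathbb Z^2)/\{\pm1\}$ the form $2\,dx\wedge dy$. Near each of the four cone points, let $v\in\mathbb R^2=\mathbb C$ be the displacement from that point. The charts $v\mapsto v^2/|v|$ make $P$ a smooth symplectic sphere of area $1$. Write $\infty$ for the class of the origin, and identify $U$ with $P\setminus\{\infty\}$.

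Put $\ell_1=x$, $\ell_2=y$, $\ell_0=x+y$ and $\rho_j=2\operatorname{dist}(\ell_j,\mathbb Z)$. The set $\{\rho_j\le c\}$ has area $c$. The levels of $\rho_j$ are circles for $0<c<1$, and arcs joining two cone points for $c=0,1$. On $\{0<\rho_j<1\}$, the flow of $\rho_j$ has period one, and the time-one map of $\rho_j^2/2$ is induced by
$$A_1=\begin{pmatrix}1&0\\2&1\end{pmatrix},\qquad A_2=\begin{pmatrix}1&-2\\0&1\end{pmatrix},\qquad A_0=\begin{pmatrix}-1&-2\\2&3\end{pmatrix}.$$
The product $A_0A_2A_1=-I$ acts trivially on $P$.

**Step 2: smoothing.** Let $f(\rho)=\lambda(\rho)(\rho-\frac12)$ and $Q_j=\rho_j^2/2-f(\rho_j)$. Then $Q_j$ lifts to a smooth function on the torus, equal to $2\ell_j(v)^2$ near every cone point. The time-one map $T_j$ of $f(\rho_j)$ is supported in $\{\frac13\le\rho_j\le\frac23\}$, and $A_j=T_j\phi^1_{Q_j}$.

Multiply $Q_j$ by $\lambda(|v|/\epsilon)$ near each cone point to obtain $Q_{j,\epsilon}\in C_c^\infty(U)$. Put
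$$A_{j,\epsilon}=T_j\phi^1_{Q_{j,\epsilon}},\qquad E_\epsilon=A_{0,\epsilon}A_{2,\epsilon}A_{1,\epsilon}.$$
The local models are homogeneous. Hence there is $C_0$ such that, for small $\epsilon$, the map $E_\epsilon$ is supported in the four discs $\{|v|<C_0\epsilon\}$. In each disc it is the $\epsilon$-dilate of one fixed area-preserving map $E$, compactly supported in $\{0<|v|<C_0\}$.

Choose area-preserving diffeomorphisms $\Psi_{j,\epsilon}:U\to D(1)$, smooth in $\epsilon\in(0,\epsilon_0]$, such that $\rho_{j,\epsilon}=1-p\circ\Psi_{j,\epsilon}$ satisfies

- $\rho_{j,\epsilon}=\rho_j$ on $\{\sqrt\epsilon\le\rho_j\le1-\sqrt\epsilon\}$;
- $\rho_{j,\epsilon}=\pi|v|^2$ on the punctured $C_0\epsilon$-disc about $\infty$.

To construct them, use action-angle coordinates on these two disjoint regions. The complement consists of an annulus and a disc with the required areas. Isotopy extension and Moser's theorem with parameters give the smooth family of extensions. Note that $|\rho_{j,\epsilon}-\rho_j|\le\sqrt\epsilon$.

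The path
$$\alpha_j^t=\phi^t_{f(\rho_{j,\epsilon})}\phi^t_{Q_{j,\epsilon}}$$
lies in $\operatorname{Ham}_c(U)$ and ends at $A_{j,\epsilon}$. Both factors change $\rho_j$ by $O(\sqrt\epsilon)$. Its Hamiltonian is therefore $\rho_j^2/2+O(\sqrt\epsilon)$, uniformly.

**Step 3: the error.** At the three cone points in $U$, generate $E$ by a Hamiltonian compactly supported in the disc $\{|v|<C_0\}$. After dilation, this Hamiltonian is $O(\epsilon^2)$.

At $\infty$, use the description of the components for an annulus to write $E=\phi^1_{h(\pi|v|^2)}\phi_K^1$. Here $h$ and $K_t$ vanish near the origin. Near and beyond $|v|=C_0$, the derivative $h'$ is an integer $\nu$, and $K_t$ is constant in space. On $U$, the dilated maps are generated by
$$\epsilon^2h(\rho_{0,\epsilon}/\epsilon^2)\qquad\text{and}\qquad\epsilon^2K_t(v/\epsilon),$$
where the latter is extended by its constant value.

Thus $E_\epsilon$ is the endpoint of a path $e^t$ in $\operatorname{Ham}_c(U)$ with Hamiltonian $\nu\rho_0+O(\sqrt\epsilon)$. The Calabi invariant $\int_0^1\!\int_U H$ depends only on the endpoint. Computing it for $E_\epsilon$ in both ways and letting $\epsilon\to0$ gives $3\cdot\frac16=\frac\nu2$. Hence $\nu=1$.

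**Step 4: conclusion.** Let $H_1,H_2,H_0$ generate $\alpha_1^t$, $\alpha_2^t$ and $(\alpha_0^t)^{-1}e^t$, respectively. Then $H_0=\rho_0-\rho_0^2/2+O(\sqrt\epsilon)$. Substituting $\rho_j=1-r$ proves (1) for small $\epsilon$.

The paths $\gamma_\epsilon^t=\alpha_2^t\alpha_1^t(\phi_{H_0}^t)^{-1}$ are loops. They depend smoothly on $\epsilon\in(0,\epsilon_0]$ and have uniformly bounded Hamiltonians. Contract $\gamma_\epsilon$ by first increasing the parameter to $\epsilon_0$, and then using one fixed smooth contraction of $\gamma_{\epsilon_0}$. The Hamiltonians in this contraction are bounded independently of $\epsilon$. Composing it with $\phi_{H_0}^t$ proves (2). ∎

## 5. The gain from three factors

For $f\in C_c([0,\infty))$, put $\langle f\rangle=[\![f(p_0)W]\!]$. For an integrable, compactly supported function $k$ on $[0,\infty)$, define
$$\chi_k(r)=\int_r^\infty k,\qquad \mathcal D(k)=\Big\langle\Big(\int_0^\infty\chi_k\Big)\beta-\chi_k\Big\rangle.$$
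By (R2), both $\langle\cdot\rangle$ and $\mathcal D$ are additive up to $\sim$. The element $\mathcal D(k)$ measures the failure of $\langle\chi_k\rangle$ to be determined by the integral of $\chi_k$.

Define $Tk(r)=\frac12k(r/2)$. Let $\Pi k(r)$ equal $k(r)$ on $[0,1)$, equal $\sum_{m\ge0}k(r+m)$ on $[1,2)$, and vanish elsewhere. Both operators preserve nonnegativity and integrals. Since $\chi_{Tk}(r)=\chi_k(r/2)$,
$$2\mathcal D(k)-\mathcal D(Tk)\sim\langle\chi_k(\cdot/2)\rangle-2\langle\chi_k\rangle.\tag{5.1}$$

**Lemma 5.1.** *We have $\mathcal D(k)\sim\mathcal D(\Pi k)$. If $k\ge0$, then $\mathcal D(k)\succeq0$.*

*Proof.* The function $l=k-\Pi k$ is supported in $[1,\infty)$ and has zero periodization. Hence $\chi_l$ is supported in $[1,\infty)$, and its periodization is the constant $\int\chi_l$. Lemma 3.2 gives $\mathcal D(l)\sim0$.

For $k\ge0$, the series $k^*=\sum_{j\ge0}2^{-j-1}(\Pi T)^jk$ converges in $L^1$. Its sum is nonnegative, has compact support, and satisfies $k=2k^*-\Pi Tk^*$. Therefore
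$$\mathcal D(k)\sim2\mathcal D(k^*)-\mathcal D(Tk^*)\succeq0$$
by (5.1) and (3.1). ∎

Put $X=\mathcal D(\mathbf 1_{[1,2]})$ and $Y=\mathcal D(\mathbf 1_{[0,1]})$.

**Proposition 5.2.** *$Y\sim0$.*

*Proof.* Take $H_j,\Psi_j$ from Lemma 4.1 with error $\epsilon\le1$. Choose smooth functions $\tilde g_j$, compactly supported in $[0,27)$ and within $\epsilon$ of $g_j$. Put $G_j=\tilde g_j\circ p\circ\Psi_j$.

For a Hamiltonian $H$, write $H^\flat_t=\lambda'(t)H_{\lambda(t)}$. Let $H_*$ be the concatenation, equal to $2H_1^\flat(2t)$ for $t\le\frac12$ and to $2H_2^\flat(2t-1)$ for $t\ge\frac12$. It generates $\phi_{H_2}^{\lambda(2t-1)}\phi_{H_1}^{\lambda(2t)}$.

Interpolate both exponents linearly to $\lambda(t)$, and then use the reparametrized homotopy of Lemma 4.1. This joins $H_*$ to $H_0^\flat$ through periodic Hamiltonians with a common time-one map. Linear interpolation similarly joins $G_j^\flat$ to $G_j$. All these Hamiltonians are bounded independently of $\epsilon$. Fix an integer $L$ large enough for Lemma 3.3 to apply to them, and to the $H_j^\flat$. **All costs below are independent of $\epsilon$.**

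Let $f$ equal $1$ on $(-\infty,L]$, decrease linearly on $[L,L+1]$, and vanish afterwards. Put $f_1=f_2=f$ and $f_0(r)=f(r/2)$. Lemmas 3.1 and 3.3 give
$$[F_{f,H_1^\flat}]+[F_{f,H_2^\flat}]\preceq[F_{f_0,H_*}]\sim[F_{f_0,H_0^\flat}].\tag{5.2}$$
Each $F_{f_j,H_j^\flat}$ is uniformly within $O(\epsilon)$ of $F_{f_j,G_j^\flat}$. Moreover, $[F_{f_j,G_j^\flat}]\sim[F_{f_j,G_j}]$ by Lemma 3.3.

Each $f_j'$ has periodization $-1$ almost everywhere. Thus
$$\big(f_j(p_0+\mathbf G_j)-f_j(p_0)+\beta(p_0)\mathbf G_j\big)W$$
is supported in $\{p_0\ge1\}$ and has zero periodization. The functions $G_j(z_i)$ and $W$ commute, because $w=1$ on $U$. Lemma 3.2 yields
$$[\![F_{f_j,G_j}]\!]\sim\langle f_j\rangle-\sum_{i=1}^3[\![\beta(p_0)G_j(z_i)W]\!].$$
Now
$$\beta(p_0)G_j(z_i)W=\frac1{29}\,G_j(z_i)\prod_{l\in\{0,1,2,3\}\setminus\{i\}}w(p_l).$$
Exchange $z_0$ with $z_i$, and carry $G_j$ to $\tilde g_j(p)$ by a Hamiltonian diffeomorphism of $D(31)$. We obtain
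$$[\![F_{f_j,G_j}]\!]\sim\langle f_j\rangle-3\langle\tilde g_j/29\rangle.\tag{5.3}$$

Given $\eta$, choose $\epsilon$ so small that each approximation above is a move with error $\eta$. The lift of (5.2), together with (5.3), then proves
$$3\big\langle(g_0-2g_1)/29\big\rangle\preceq\langle f_0\rangle-2\langle f\rangle.$$
By (5.1) and Lemma 5.1, the right side is equivalent to
$$2\mathcal D(\mathbf 1_{[L,L+1]})-\mathcal D(\tfrac12\mathbf 1_{[2L,2L+2]})\sim X.$$
Adding $29$ copies gives
$$3\langle g_0-2g_1\rangle\preceq29X.\tag{5.4}$$

The function $g_0-2g_1$ has integral zero. It equals $-\chi_k$ for $k(r)=(2-r/9)\mathbf 1_{[0,27]}(r)$. Hence $\langle g_0-2g_1\rangle=\mathcal D(k)$. On $[0,1)$ we have $\Pi k\ge1$, and on $(1,2)$,
$$\Pi k(r)=\sum_{m=0}^{25}\Big(2-\frac{r+m}{9}\Big)=\frac{143-26r}{9}>10.$$
Lemma 5.1 therefore gives $\mathcal D(k)\succeq Y+10X$. Substituting in (5.4),
$$3Y+30X\preceq29X.$$
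Since $X\succeq0$ and $Y\succeq0$, it follows that $Y\sim0$. ∎

We can now reverse the splitting inequality.

**Proposition 5.3.** *Let $\chi\ge0$ be smooth and nonincreasing on $[0,\infty)$, with support in $[0,1]$. Put $b_\chi=\prod_{j=0}^{d-1}\chi(p_j)$. Then*
$$[b_\chi(z/\sqrt2)]\sim2^d[b_\chi],$$
*uniformly in $\chi$.*

*Proof.* Set
$$V=u\prod_{i=1}^3w(p_i/q),\qquad F_0=(1-p_0/q)_+V.$$
By (5.1), Proposition 5.2 and Lemma 5.1,
$$\Delta F_0\sim2Y-\mathcal D(T\mathbf 1_{[0,1]})\preceq0.$$
On the support of $V$ we have $1<q<2$. So for small $a>0$, the function $F_0-a\chi(p_0)V$ is nonnegative and nonincreasing in $p_0$. By (3.1) and (R2),
$$\Delta(a\chi V)\preceq\Delta F_0\preceq0.$$
Rule (R1) removes $a$ without changing the cost. Thus $\Delta(\chi V)\preceq0$ uniformly in $\chi$.

There is an open ball $B'\subset\mathbb C^{d-1}$ on which $V=1$. Any $v\in C_c^\infty(B')$ with $0\le v\le1$ commutes with $V$ and satisfies $v\le V$. Applying (3.1) to $\chi v$ and $\chi(V-v)$ gives
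$$0\preceq\Delta(\chi v)\preceq\Delta(\chi V)\preceq0.$$
Translate $B'$ to the origin, dilate by a fixed large factor, and use (R1). We obtain $\Delta(\chi v)\sim0$ uniformly for all $\chi$ as in the statement and all smooth $v\ge0$ supported in $\overline{D(2)}^{\,d-1}$. Apply this successively in each coordinate. ∎

## 6. Proof of Theorem B

Let $Q=(-\frac12,\frac12)^{2d}$, and fix an area-preserving diffeomorphism $\iota:(-\frac12,\frac12)^2\to D(1)$. For small $\delta>0$, choose $\chi$ as in Proposition 5.3, equal to $1$ on $[0,1-2\delta]$ and to $0$ on $[1-\delta,\infty)$. Set
$$\kappa=b_\chi\circ(\iota\times\dots\times\iota)\in C_c^\infty(Q).$$
Then $0\le\kappa\le1$, and $\kappa=1$ on any prescribed compact subset of $Q$ once $\delta$ is small. Also, $\kappa$ and $b_\chi$ differ by a Hamiltonian diffeomorphism of a fixed ball.

For an axis-parallel cube $C$, let $\kappa_C$ be the translated and dilated copy of $\kappa$ in $C$. Put $\bar\kappa_C=\kappa_C/\operatorname{vol}C$. Two applications of Proposition 5.3 give
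$$[\bar\kappa_Q]\sim[\bar\kappa_{Q/2}]\tag{6.1}$$
at a cost $N$ independent of $\delta$.

**Step 1: all scales at once.** We claim that
$$[\bar\kappa_Q]\sim[\bar\kappa_{2^{-J}Q}]\quad\text{uniformly in }J\text{ and }\delta.\tag{6.2}$$
Fix $a\in\mathbb C^d$ of large norm. The balls $2^{-j}(a+B(N))$, $j\ge0$, are disjoint and lie in one ball $B(N')$. The operator
$$F\longmapsto\sum_{j=0}^{J-1}4^{dj}F(2^jz-a)$$
takes each $(N,\eta)$-move to a single $(N',4^{dJ}\eta)$-move. Applied to (6.1), it gives the uniform relation
$$\Big[\sum_{j<J}\bar\kappa_{C_j}\Big]\sim\Big[\sum_{j<J}\bar\kappa_{C_j'}\Big],\qquad C_j=2^{-j}(a+Q),\quad C_j'=2^{-j}(a+Q/2).$$
As $t$ decreases from $1$ to $\frac12$, the cubes $2^{-j}(ta+Q/2)$ keep disjoint closures. One Hamiltonian diffeomorphism of a fixed ball therefore translates every $C_j'$ to $C_{j+1}$. Using (M1) and cancelling $[\sum_{0<j<J}\bar\kappa_{C_j}]$ gives $[\bar\kappa_{C_0}]\sim[\bar\kappa_{C_J}]$. This proves (6.2).

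**Step 2: arbitrary weights.** Subdivide $Q$ into cubes of side $2^{-J}$, where $J\ge2$. Let $Q_1,\dots,Q_m$ be those whose closures lie in $Q$. Take $\delta$ so small that $\kappa=1$ near their closures.

One Hamiltonian diffeomorphism $\psi$ of a fixed ball permutes the functions $\kappa_{Q_i}$ cyclically. To construct it, spread the centres of the cubes by a factor of four, translate the cubes one at a time along the resulting corridors, and undo the spreading.

Every linear combination of the $\kappa_{Q_i}$ with coefficient sum zero has the form $G-G\circ\psi$, where $G$ is another linear combination of them. All such combinations commute. Hence
$$\Big[\sum_i c_i\kappa_{Q_i}\Big]\sim\Big[\Big(\sum_i c_i\Big)\kappa_{Q_1}\Big]$$
uniformly. Together with (6.2) and (R1), this shows that every $F=A\kappa+\sum_i c_i\kappa_{Q_i}$ satisfies
$$[F]\sim\Big[\frac{\int F}{\int\kappa}\,\kappa\Big],\tag{6.3}$$
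uniformly in $J,\delta,A$ and the $c_i$.

**Step 3: approximation.** By dilation, it suffices to treat $H,K\in C_c(Q/2)$. Fix $A>\|H\|_\infty$, and put
$$m_i=\max_{\overline{Q_i}}H,\qquad F=A\kappa-\sum_i(A-m_i)\kappa_{Q_i}.\tag{6.4}$$
On $\overline{Q_i}$ we have $F\ge m_i\ge H$. Elsewhere $F\ge0=H$. Letting first $\delta\to0$ and then $J\to\infty$, we get $\int F\to\int H$.

Apply the same construction to $-K$. For any $\eta>0$, we obtain functions $F\ge H$ and $F'\le K$ as in (6.3), with the same $\kappa$, such that $\int F\le\int F'+\eta\int\kappa$. The right sides of (6.3) for $F$ and $F'$ are then related by one move (M2) with error $\eta$. Thus $[H]\preceq[K]$ uniformly. ∎

## 7. Realizing the relations with handles

**Lemma 7.1.** *There are integers $g,N$, depending only on $d$, with $\overline Q\subset B(N)$ and the following property. Let $H,K\in C_c^\infty(Q)$ satisfy $\int H\le\int K$, and let $\eta>0$. Then there are smooth paths $P^\tau,a_i^\tau,b_i^\tau$ in $\operatorname{Ham}_c(B(N))$, starting at the identity, such that*
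$$\phi_K^{\lambda(\tau)}=P^\tau\Big(\prod_{i=1}^g[a_i^\tau,b_i^\tau]\Big)\phi_H^{\lambda(\tau)}\qquad(0\le\tau\le1),\tag{7.1}$$
*and the Hamiltonian of $P^\tau$ is at least $-\eta$.*

*Proof.* By Theorem B, $[K]-[H]$ is a sum of at most $N$ $(N,\eta')$-moves, for any $\eta'>0$. Replace each nonsmooth function that occurs by one smooth $\eta'$-approximation. The formal identity persists, with error $3\eta'$.

In the free group on letters $x_F$, associate to each move the corresponding word
$$(x_{F+F'}x_{F'}^{-1}x_F^{-1})^{\pm1}\qquad\text{or}\qquad x_{F'}x_F^{-1}.$$
Let $\mathsf w$ be their product. The word $\mathsf w^{-1}x_Kx_H^{-1}$ has length at most $3N+2$ and is trivial in the abelianization. It is therefore a product of at most $3N+2$ commutators, by induction using $x\mathsf u x^{-1}\mathsf v=[x,\mathsf u]\mathsf u\mathsf v$.

Substitute the path $\phi_F=(\phi_F^{\lambda(\tau)})_\tau$ for $x_F$. Words of the first type become trivial. A word of the second type becomes
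$$(\phi_{F'}\phi_{F\circ\psi}^{-1})\,(\psi^{-1}\phi_F\psi\phi_F^{-1}).$$
The first factor has Hamiltonian at least $-3\eta'\max\lambda'$. The second is a commutator. In it, we may replace $\psi$ by a path from the identity that equals $\psi$ for $\tau\ge\frac13$.

Move all the first factors to the left, which only conjugates the commutators. Their product has Hamiltonian at least $-3N\eta'\max\lambda'$. Take $\eta'$ small and $g=4N+2$. ∎

Fix these $g,N$, and write $B=B(N)$ and $n=d+1$.

### Connections

Let $(\Sigma,\sigma)$ be a compact symplectic surface with connected boundary. A *connection* is a one-form $\mathcal A$ on $\Sigma\times B$ that has compact support and vanishes on vectors tangent to $B$. Put
$$\Omega_{\mathcal A}=\sigma+\omega_0+d\mathcal A.$$
We need two cases, in which direct expansion gives
$$\Omega_{\mathcal A}^{\,n}=\begin{cases}n(\sigma+\partial_sG\,ds\wedge dt)\wedge\omega_0^d,&\mathcal A=G(s,t,z)\,dt\ \text{ locally},\\ n(\sigma+K\,d\alpha)\wedge\omega_0^d,&\mathcal A=K(z)\alpha,\ \ \alpha\in\Omega^1(\Sigma).\end{cases}\tag{7.2}$$

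Parametrize $\partial\Sigma$ by $r\in[0,1]$ *against* its orientation, and write $\mathcal A=-G_r\,dr$ there. The characteristics of $\partial\Sigma\times B$ are directed by $\partial_r+X_{G_r}$. We call $\phi_G^1$ the *holonomy*.

**Lemma 7.2.** *Let $\mathcal A_\tau$, $0\le\tau\le1$, be a smooth family of connections with constant holonomy, such that every $\Omega_{\mathcal A_\tau}$ is symplectic. Suppose the connections vanish over a fixed neighbourhood of a boundary arc $I$ containing the base point. Then $\Omega_{\mathcal A_0}$ and $\Omega_{\mathcal A_1}$ are related by a compactly supported diffeomorphism of $\Sigma\times B$ that is the identity near $I\times B$. The same holds with any ball in place of $B$.*

*Proof.* On $\partial\Sigma\times B$, define
$$f_\tau(r,\phi^r_{G^\tau}z)=-\int_0^r(\partial_\tau G^\tau_{r'})(\phi^{r'}_{G^\tau}z)\,dr'.$$
By the variation formula for flows, $-f_\tau(1,\cdot)$ is the compactly supported Hamiltonian generating $\tau\mapsto\phi^1_{G^\tau}$. It is therefore zero. So $f_\tau$ is well defined and vanishes over a neighbourhood of $I$. Extend it smoothly, with compact support, so that it vanishes near $I\times B$.

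The form $df_\tau-\partial_\tau\mathcal A_\tau$ annihilates the boundary characteristics. Hence the vector field defined by
$$\iota_{V_\tau}\Omega_{\mathcal A_\tau}=df_\tau-\partial_\tau\mathcal A_\tau$$
is tangent to the boundary. It has compact support, and its flow pulls $\Omega_{\mathcal A_\tau}$ back to $\Omega_{\mathcal A_0}$. ∎

### A fixed surface

Build an oriented surface $\Sigma$ of genus $g$ by attaching squares $[0,1]^2\ni(s,t)$ to a central disc. Three *tabs* are attached along their sides $s=0$. There are also $2g$ *bands*, attached along their sides $t=0,1$ in $g$ interlaced pairs. Travelling against the boundary orientation, one meets in order:

1. an arc $I$ on the boundary of the central disc, called the *port*;
2. the *output tab*;
3. the pairs of bands, numbered $g,\dots,1$;
4. the *spare tab*;
5. the *input tab*.

Round the corners slightly. All our connections will vanish near them. Fix an area form $\sigma_1$ equal to $ds\wedge dt$ on the tabs, and let $\sigma=\epsilon\sigma_1$ with $0<\epsilon\le1$.

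Let $\alpha=\lambda(s)\lambda'(t)\,dt$ on the input tab, extended by zero. Then $d\alpha\ge0$ and $\int d\alpha=1$. For $0\le K\in C_c^\infty(Q)$ put
$$\mathcal Y(K)=(\Sigma\times B,\Omega_{K\alpha}).$$
By (7.2), it is symplectic and has volume $\int K+O(\epsilon)$. Let $\Sigma^{\rm out}$ be a smooth disc in the union of the central disc and the output tab, containing that tab and a neighbourhood of the port.

**Proposition 7.3.** *Let $0\le H\in C_c^\infty((\frac14,\frac34)\times Q)$. Suppose that the functions $H_t$ commute pairwise and that $\iint H\le\int K$. Equip $\Sigma^{\rm out}\times B$ with the connection $\lambda(s)H_t\,dt$ on the output tab, extended by zero. The resulting symplectic manifold embeds into $\mathcal Y(K)$, by a map equal to the identity near $I\times B$.*

*Proof.* Apply Lemma 7.1 to $\bar H=\int H_t\,dt$ and $K$. Define $\mathcal A_\tau$ to vanish on the central disc, and as follows elsewhere.

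- On the output tab, use $\lambda(\tau)\lambda(s)H_t\,dt$. Since the $H_t$ commute, this contributes $\phi_{\bar H}^{\lambda(\tau)}$ to the holonomy.
- On each band, use $G_t\,dt$ with $G$ independent of $s$. Choose the transport along the two bands of the $i$-th pair to follow $t\mapsto a_i^{\tau\lambda(t)}$ and $t\mapsto b_i^{\tau\lambda(t)}$. With the appropriate order and directions, the pair contributes $[a_i^\tau,b_i^\tau]$.
- On the spare tab, use $\lambda(s)G_{1-t}\,dt$, where $G$ generates $t\mapsto P^{\tau\lambda(t)}$. This contributes $P^\tau$.
- On the input tab, use $(1-\lambda(\tau))K\alpha$. This contributes $\phi_K^{1-\lambda(\tau)}$.

Then $\mathcal A_0=K\alpha$. By (7.1), the total holonomy is always $\phi_K^1$. By (7.2), all the forms are symplectic if $\eta(\max\lambda')^2<\epsilon$. Apply Lemma 7.2 and restrict to $\Sigma^{\rm out}\times B$ at $\tau=1$. ∎

The next lemma is Guth's construction [G].

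**Lemma 7.4.** *Each $\overline{\mathcal Y}(K)=(\Sigma\times\overline B,\Omega_{K\alpha})$ embeds into $\mathbb R^{2n}$. Moreover, $\overline{\mathcal Y}(0)$ embeds into a ball $B^{2n}(C_n)$ independent of $\epsilon\le1$.*

*Proof.* On the input tab, apply
$$(s,t,z)\longmapsto\big(s+\lambda(s)\lambda'(t)K(z)/\epsilon,\,t,\,z\big).$$
This embeds $\overline{\mathcal Y}(K)$ into the product of $\overline B$ with a surface having a longer tab. By Moser's theorem, a compact surface with boundary embeds into any diffeomorphic surface of larger area. It thus suffices to embed products $\Sigma'\times\overline B$, where $\Sigma'\cong\Sigma$ has arbitrarily large area.

Immerse $\Sigma'$ in the plane with a large central disc, and pull back the area form. Arrange that the only overlaps are one crossing for each pair of bands. Near a crossing, take one band to be $\{|s|\le1,\ |t|\le\Lambda\}$. Arrange also that the rest of the surface meets the rectangle $\{|s|\le2,\ |t|\le\Lambda\}$ only in the other band $\{|t|\le1\}$, and that these rectangles are disjoint.

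Over the first band, apply the symplectic map
$$(s,t,x_0,y_0)\longmapsto\big(s+h'(t)y_0,\ t,\ x_0+h(t),\ y_0\big),$$
where $z_0=x_0+iy_0$. Here $h\in C_c^\infty((-\Lambda,\Lambda))$ is a constant greater than the diameter of $B$ on $[-1,1]$. For large $\Lambda$ we can arrange $|h'y_0|<1$, so the modified band stays over the rectangle. Over the crossing, the two fibres are now disjoint. The immersion of the product has become an embedding. ∎

## 8. Proofs of Theorem A and the corollaries

*Proof of Theorem A.* The volume condition is necessary. For sufficiency, put $d=n-1\ge6$ and $\gamma_n=\pi/(16C_n)$. Rescale so that $c=\pi/16$. Then $B^{2d}(c)\subset Q/2$ and $c_G(M)>C_n$. After passing to a connected open subset, we may assume that $M$ has finite volume and no boundary, still contains $B^{2n}(C_n)$, and satisfies $\operatorname{vol}Z<\operatorname{vol}M$.

**Step 1: enclosing $Z$ in a subgraph.** After an area-preserving affine change of $(s,t)$ that preserves the $s$-direction, the projection $Z'$ of $Z$ along the $s$-axis lies in $O=(\frac13,\frac23)\times Q/2$. Its fibres are intervals $[f_-,f_+]$, with $f_-$ lower semicontinuous and $f_+$ upper semicontinuous on $Z'$.

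Approximate $f_\pm$ monotonically by continuous functions, and extend the approximations to a small neighbourhood of $Z'$. This gives $F\in C_c^\infty(O)$ and $0\le G\in C_c(O)$ with
$$Z\subset\{F\le s\le F+G\},\qquad \iint G<\operatorname{vol}M.$$
Apply $S_{-F}^{-1}$ from (1.1). It replaces $F$ by zero and $G_t$ by $G_t\circ\phi_{-F}^t$, without changing the integral.

Now apply (6.4) to $G_t$, with $A,J,\delta$ independent of $t$, and with smooth functions $m_i(t)$ slightly larger than $\max_{\overline{Q_i}}G_t$. Multiply the result by a cutoff in $t$ equal to $1$ on $[\frac13,\frac23]$. We obtain $H\in C_c^\infty((\frac14,\frac34)\times Q)$ with $H\ge G$ and $\iint H<\operatorname{vol}M$. The $H_t$ commute, being combinations of $\kappa$ and the $\kappa_{Q_i}$. It remains to embed
$$Z_H=\{0\le s\le H_t(z),\ \tfrac13\le t\le\tfrac23,\ z\in\overline Q\}.$$

**Step 2: filling $M$.** Embed $\mathcal Y_0=\overline{\mathcal Y}(0)$ in $M$ by Lemma 7.4. Fix $0\le K\in C_c^\infty(Q)$ with $\int K=1$. The volumes of $\mathcal Y_0$ and $\overline{\mathcal Y}(K)$ are $O(\epsilon)$ and $1+O(\epsilon)$.

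By Lemma 7.4, $\overline{\mathcal Y}(K)$ is symplectomorphic to a compact subset of $\mathbb R^{2n}$ of positive volume. Apply Vitali's covering theorem to its translates and dilates in Darboux charts. This gives finitely many disjoint copies
$$\mathcal Y_i=(\Sigma\times\overline B,\,r_i\Omega_{K\alpha})\subset M\setminus\mathcal Y_0,\qquad i=1,\dots,m,$$
that cover all but $\epsilon$ of the remaining volume. If $\epsilon$ was chosen small enough, then
$$V:=\sum_{i=1}^m r_i^n>\iint H.$$
Rescaling the fibre identifies $\mathcal Y_i$ with $\Sigma_i\times\overline{B(r_iN)}$. Here $\Sigma_i=(\Sigma,r_i\sigma)$, and the connection is $K_i\alpha$ with $K_i=r_iK(z/\sqrt{r_i})$. Thus $\int K_i=r_i^n$. Proposition 7.3 applies to each copy by scaling. Write $\Sigma_0$ for the base of $\mathcal Y_0$, and put $r_0=1$.

**Step 3: connecting the copies.** Form a surface $S$ by joining the port of $\Sigma_0$ to the port of each other $\Sigma_i$ with a strip. Extend the area form over the strips, and let $c_i$ be their core arcs.

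Each $\mathcal Y_i$ has connected boundary, so the complement of their union in $M$ is connected. The given embeddings extend symplectically a little past the ends of the arcs $c_i\times\{0\}$. Continue them to disjoint embeddings of these arcs in the complement.

The differentials extend along the arcs to compatible symplectic isomorphisms of tangent spaces, because the stabilizer of a nonzero vector in $\operatorname{Sp}(2n)$ is connected. The relative Moser theorem then extends the embeddings symplectically to neighbourhoods of the arcs. After narrowing the strips, we obtain an embedding
$$\bigcup_{i=0}^m\mathcal Y_i\ \cup\ \big(S\times B(\varrho)\big)\hookrightarrow M$$
for some $\varrho>0$, with the product form over the strips. Shrink $\varrho$ so that $B(\varrho)\subset\sqrt{r_i}\,Q$ for all $i$.

**Step 4: collecting the volume.** Choose $0\le b\in C_c^\infty(B(\varrho))$ with $\int b=1$. In each $\mathcal Y_i$ with $i\ge1$, apply Proposition 7.3 with output $r_i^n\lambda'(t)b(z)$. These embeddings are the identity near the ports, so they glue to the identity elsewhere.

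Let $S'$ be obtained from $S$ by replacing each $\Sigma_i$, $i\ge1$, with $\Sigma_i^{\rm out}$. Its boundary is connected. We have embedded
$$(\Sigma_0\times B)\cup\big(S'\times B(\varrho)\big)$$
into $M$, with a connection $b\alpha'$. The form $\alpha'$ vanishes on $\Sigma_0$, and satisfies $d\alpha'\ge0$ and $\int d\alpha'=V$.

Let $\alpha$ now denote the form on the input tab of $\Sigma_0$. By (7.2), the connections
$$b\big((1-\tau)\alpha'+\tau V\alpha\big)$$
define symplectic forms on $S'\times B(\varrho)$. By Stokes' theorem, their holonomy is always $\phi_b^V$. The diffeomorphism given by Lemma 7.2 is compactly supported, so it extends by the identity over $\Sigma_0\times B$. Restricting to $\Sigma_0\times B$ at $\tau=1$ gives an embedding
$$\mathcal Y(Vb)\hookrightarrow M.$$

**Step 5: converting it.** Since $\iint H<V$, Proposition 7.3 embeds the output tab, with connection $\lambda(s)H_t\,dt$, into $\mathcal Y(Vb)$. Over $\frac14<t<\frac34$, the map
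$$(s,t,z)\longmapsto\big(\epsilon s+\lambda(s)H_t(z),\,t,\,z\big)$$
identifies it symplectically with $\{0\le s\le\epsilon+H_t(z),\ z\in B\}$. The interior of this region contains the translate of $Z_H$ by $\epsilon/2$ in the $s$-direction. ∎

*Proof of Corollary 1.1.* Translate the convex sets so that their projections to the $t$-axis are disjoint. Their union is $s$-convex, so Theorem A applies. For $k$ in the stated range, $k$ equal balls of total volume at most $\operatorname{vol}M$ have capacity less than $\gamma_nc_G(M)$. ∎

*Proof of Corollary 1.2.* The set $\{p_0\le p_1=\dots=p_{n-1}\le1\}\subset\mathbb C^n$, with $z_0=s+it$, is compact, star-shaped and $s$-convex. It has volume zero and contains the monotone torus. By Theorem A, any finite number of copies embeds disjointly into $B^{2n}(R)$, provided $R>n/\gamma_n$. By the extension after restriction principle [EH], each of these embeddings agrees on the set with a Hamiltonian diffeomorphism of $\mathbb C^n$. ∎

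*Proof of Corollary 1.3.* Let $N$ be the cost in Theorem B for $B(1)$, and put $R=N+1$. Choose $0\le h\in C_c^\infty(B(R))$ equal to $1$ on $B(N)$. As in Lemma 7.1, we may use moves involving only smooth functions.

Extend $\zeta$ additively to formal sums. It vanishes on moves (M1). Since $h$ commutes with every function supported in $B(N)$, it is at least $-\eta\zeta(h)$ on moves (M2). Letting $\eta\to0$, we find that $\int H\le\int K$ implies $\zeta(H)\le\zeta(K)$ for $H,K\in C_c^\infty(B(1))$. Hence $\zeta(H)=\zeta(b)\int H$ for any $b\in C_c^\infty(B(1))$ of integral one. ∎
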